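# The Periodic Points and the Lyapunov Exponents of a Kähler Automorphism

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

Let $f$ be a holomorphic automorphism of a compact connected Kähler manifold $X$ of dimension $k$. Assume that the action of $f$ on cohomology has a simple dominant eigenvalue $\lambda>1$, as it does for every surface automorphism of positive entropy. By the work of Cantat [C], Dinh–Sibony [DS] and De Thélin–Dinh [DTD], $f$ then has a unique measure $\mu$ of maximal entropy. A basic problem is to determine the sum
$$\chi(f)=\chi_1+\cdots+\chi_k=\int_X\log|\det Df|\,d\mu$$
of its Lyapunov exponents, which is the rate at which $f$ expands or contracts volume.

For endomorphisms of projective space, the formulas of Przytycki [Pr], DeMarco [DeM], Bedford–Jonsson [BJ] and Bassanelli–Berteloot [BB] express this sum through the Green function on the critical set. An automorphism has no critical set, and here the known evaluations come from an invariant volume form. Thus $\chi(f)=0$ in Kodaira dimension zero [Gu], and $\chi(f)=\log|c|$ if a meromorphic volume form satisfies $f^*\Omega=c\,\Omega$ (see [Mc], [CD]).

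However, Bedford–Kim [BK] and Lesieutre [Le] have constructed automorphisms of rational surfaces with no invariant curve, and hence with no such form. In general, equidistribution of periodic points gives $\chi(f)$ only as a limit (see [BLS], [BDM], and for Kähler automorphisms [LZ]). To our knowledge no closed formula was available, even for surfaces.

In this paper we solve this problem in every dimension. Let $J_n$ be the sum of $\log|\det Df^n|$ over the fixed points of $f^n$, counted with their indices. Let $P$ be the minimal polynomial of $f^*$ on $H^*(X,\mathbf C)$, and write $P(t)=(t-\lambda)\sum_{n=1}^m q_nt^{n-1}$. Our main result (Theorem 3) is the exact formula
$$\chi(f)=\frac1{\lambda P'(\lambda)}\sum_{n=1}^m q_n\frac{J_n}{n}.\tag{1.1}$$
Thus $\chi(f)$ is determined by the periodic points whose period is at most the total Betti number of $X$. These points need not be isolated.

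The proof rests on a Lefschetz formula with logarithmic weights, valid for every automorphism. The formula of Atiyah–Bott [AB] computes sums of integer powers of the Jacobians, but does not reach their logarithms. For these we use a secondary invariant. Localization of such invariants at the zeros of a vector field goes back to Bott and Futaki–Morita [FM]. Phong and Sturm [PS] realize the Futaki character as the action of automorphisms on a Deligne pairing [De], and compute its modulus by the change of metric formula. The operator $N$ below is an analogue of that formula for arbitrary cohomology classes. We also use Green forms of logarithmic type, as in Gillet–Soulé [GS].

The paper is arranged as follows. In Section 2 we state the weighted Lefschetz formula (Theorem 1), construct $N$, and reduce Theorem 1 to a fixed point formula for a single automorphism (Theorem 2). Section 3 proves Theorem 2 on the blow-up of the diagonal. In Section 4 we prove (1.1). We deduce that $\chi(f)$ is zero or transcendental when $f$ is defined over $\overline{\mathbf Q}$ (Theorem 4), and that it is pluriharmonic in families (Theorem 5).

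## 2. A Lefschetz formula with logarithmic weights

### 2.1 Statement.

Fix a Kähler form $\kappa$ on $X$ and put $dd^c=\frac{i}{\pi}\partial\bar\partial$. Until Section 4, $f$ is an arbitrary automorphism.

A *cocycle* for $f$ is a pair $(\omega,\rho)$, consisting of a smooth closed real $(1,1)$-form and a smooth real function, such that
$$dd^c\rho=f^*\omega-\omega.\tag{2.1}$$
The main example is the *Jacobian cocycle* $\rho=\log|\det Df|$, where norms are taken with respect to $\kappa$. If $\kappa^k$ is locally $e^{2u}$ times the coordinate volume form, then (2.1) holds with $\omega=dd^cu$.

Put $\rho_n=\sum_{j=0}^{n-1}\rho\circ f^j$. Then $(\omega,\rho_n)$ is a cocycle for $f^n$. By (2.1), $\rho_n$ pulls back to a pluriharmonic function on a resolution of any irreducible component of $\mathrm{Fix}(f^n)$. It therefore has a constant value $\rho_n(Z)$ on each connected component $Z$.

Let $\mathrm{ind}(Z)\in\mathbf Z$ be the fixed point index of $f^n$ in a small neighborhood of $Z$. For an isolated fixed point this is its multiplicity. Define
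$$S_n=\sum_Z\mathrm{ind}(Z)\,\rho_n(Z),$$
where $Z$ runs over the connected components of $\mathrm{Fix}(f^n)$. For the Jacobian cocycle we write $J_n$ in place of $S_n$.

Let $M=f^*$ act on $H^*(X,\mathbf C)$, and let $\mathrm{str}$ denote the trace on even degrees minus the trace on odd degrees.

**Theorem 1.** *For every cocycle there is an endomorphism $N$ of $H^*(X,\mathbf C)$, preserving the Hodge decomposition, such that*
$$S_n=n\,\mathrm{str}(NM^{n-1})\qquad\text{for all }n\ge1.$$

**Corollary 1.** *If $P(t)=\sum_{i=0}^mp_it^i$ is the minimal polynomial of $M$, then*
$$\sum_{i=0}^mp_i\frac{S_{n+i}}{n+i}=0\qquad\text{for all }n\geq1.$$
*The series $\sum_{n\ge1}S_nt^n/n$ is the rational function $t\,\mathrm{str}\big(N(1-tM)^{-1}\big)$.*

### 2.2 Hodge theory

We collect the standard facts that we need on a compact Kähler manifold. Let $\Pi$ be the harmonic projection, which acts also on currents. For smooth forms, write $u\equiv v$ if $u-v\in\mathrm{Im}\,\partial+\mathrm{Im}\,\bar\partial$. This relation is preserved by holomorphic pull back and by multiplication with closed forms of pure type, and it implies $\Pi u=\Pi v$. All forms below have pure type.

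(a) If $u$ is smooth and $dd^cu=0$, then $u\equiv\Pi u$.

(b) There is a real linear operator $G$ of bidegree $(-1,-1)$, with $\Pi G=0$, such that $u=\Pi u+dd^cGu$ for every closed form $u$. One takes for $G$ a constant multiple of $\partial^*\bar\partial^*\mathcal G^2$, where $\mathcal G$ is the Green operator. It is pseudodifferential of order $-2$. In real dimension $r>2$ its kernel is therefore $O(\mathrm{dist}(x,y)^{2-r})$.

(c) If $b$ is harmonic, then $\int u\wedge b=\int\Pi u\wedge b$. In particular $\int Gu\wedge b=0$.

(d) We have $\rho\,dd^cv\equiv dd^c\rho\wedge v$ for a function $\rho$, and $\int u\wedge dd^cv=\int dd^cu\wedge v$.

We identify $H^*(X,\mathbf C)$ with the space $\mathcal H$ of harmonic forms, so that $M^n=\Pi f^{n*}$. For $a\in\mathcal H$ put
$$La=\Pi(\omega\wedge a),\qquad Ua=G(\omega\wedge a).$$
Then
$$\omega\wedge a=La+dd^cUa,\qquad \Pi U=0.\tag{2.2}$$
Since $f$ fixes the class of $\omega$, we have $LM=ML$.

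### 2.3 The secondary operator

Let $h$ be an automorphism with a cocycle $(\omega,\rho)$. For $a\in\mathcal H$ define
$$\Phi(a)=\rho\,h^*a+\omega\wedge G(h^*a)-h^*Ua,\qquad N(h,\rho)\,a=\Pi\,\Phi(a).\tag{2.3}$$
Each term of $\Phi$ preserves bidegree.

**Theorem 2.** *With the sum taken over the connected components of $\mathrm{Fix}(h)$,*
$$\mathrm{str}\,N(h,\rho)=\sum_Z\mathrm{ind}(Z)\,\rho(Z).$$

We prove this in Section 3.

### 2.4 Proof of Theorem 1.

Let $\Phi_n$ and $N_n$ be the operators (2.3) for $(f^n,\rho_n)$, and put $N=N_1$.

**Lemma 1.** *There are endomorphisms $C_n$ of $\mathcal H$, of bidegree $(-1,-1)$, such that*
$$N_n=\sum_{j=0}^{n-1}M^jNM^{n-1-j}+C_nL-LC_n.\tag{2.4}$$

*Proof.* Fix $a\in\mathcal H$. Put $b=M^na$ and $w=G(f^{n*}a)$, so that $f^{n*}a=b+dd^cw$. From (2.1) and (2.2) we find
$$dd^c\Phi_n(a)=f^{n*}La-\omega\wedge b.$$
Since $Lb=M^nLa$, the form $\Phi_n(a)+Ub-G(f^{n*}La)$ is $dd^c$-closed. By (a),
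$$\Phi_n(a)+Ub\equiv N_na+G(f^{n*}La).\tag{2.5}$$

Define $K_n=\Pi f^*Gf^{n*}$ on $\mathcal H$, so that $K_na=\Pi f^*w$. We have $f^{(n+1)*}a=f^*b+dd^cf^*w$. Hence (d) and (a) give respectively
$$\rho\,f^{(n+1)*}a\equiv\rho\,f^*b+(f^*\omega-\omega)\wedge f^*w,$$
$$G(f^{(n+1)*}a)\equiv G(f^*b)+f^*w-K_na.$$
Insert these in the definition of $\Phi_{n+1}$, using $\rho_{n+1}=\rho+f^*\rho_n$. The two terms $\omega\wedge f^*w$ cancel, and we obtain
$$\Phi_{n+1}(a)\equiv\Phi_1(b)+f^*\big(\Phi_n(a)+Ub\big)-\omega\wedge K_na.$$
Substituting (2.5) and applying $\Pi$ yields
$$N_{n+1}=NM^n+MN_n+K_nL-LK_n.$$
Since $M$ commutes with $L$, (2.4) follows by induction, with $C_1=0$ and $C_{n+1}=MC_n+K_n$. ∎

The operators $C_n$ and $L$ have even degree, so their commutator has supertrace zero. Thus $\mathrm{str}\,N_n=n\,\mathrm{str}(NM^{n-1})$. By Theorem 2, applied to $(f^n,\rho_n)$, the left side is $S_n$. This proves Theorem 1, and Corollary 1 follows from $P(M)=0$.

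## 3. The fixed point formula.

If $h$ is the identity, then $\rho$ is constant and $N(h,\rho)$ is multiplication by $\rho$. Both sides in Theorem 2 are then $\rho$ times the Euler characteristic. So we assume $h\ne\mathrm{id}$.

The graph of $h$ may meet the diagonal in a singular set of positive dimension. To handle this we blow up the diagonal. We then use the interchange of the two factors to show that the exceptional divisor makes no unwanted contribution.

### 3.1 The diagonal

Let $Y=X\times X$, with the product metric. Let $\Delta$ be the diagonal, $\Gamma=\{(x,h(x))\}$ the graph, and $\sigma(x,y)=(y,x)$. We write $a\otimes b=pr_1^*a\wedge pr_2^*b$ and $\omega_i=pr_i^*\omega$. The harmonic forms on $Y$ are the elements of $\mathcal H\otimes\mathcal H$.

Choose a basis $e_i$ of $\mathcal H$ consisting of forms of pure type. Put $\epsilon_i=(-1)^{\deg e_i}$, and let $e_i^\vee\in\mathcal H$ satisfy $\int_Xe_i^\vee\wedge e_j=\delta_{ij}$. The harmonic representative of the class of $\Delta$ is
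$$\alpha=\sum_i\epsilon_i\,e_i^\vee\otimes e_i,$$
and $\sigma^*\alpha=\alpha$. Define the smooth $(k,k)$-form
$$B=(1\otimes U-U\otimes1)\,\alpha.$$
The class $(\omega_2-\omega_1)\cdot[\Delta]$ vanishes, so its harmonic representative $(1\otimes L-L\otimes1)\alpha$ is zero. Hence (2.2) gives
$$dd^cB=(\omega_2-\omega_1)\wedge\alpha,\qquad\sigma^*B=-B.\tag{3.1}$$

**Lemma 2.** $\displaystyle\ \mathrm{str}\,N(h,\rho)=\int_\Gamma\big((pr_1^*\rho)\,\alpha-B\big).$

*Proof.* The right side equals
$$\sum_i\epsilon_i\int_X\big(\rho\,e_i^\vee\wedge h^*e_i-e_i^\vee\wedge h^*Ue_i+Ue_i^\vee\wedge h^*e_i\big).$$
By (b), (c), (d) and (2.2),
$$\int Ue_i^\vee\wedge h^*e_i=\int Ue_i^\vee\wedge dd^cG(h^*e_i)=\int e_i^\vee\wedge\omega\wedge G(h^*e_i).$$
So the sum is $\sum_i\epsilon_i\int e_i^\vee\wedge\Phi(e_i)$, which is $\mathrm{str}\,\Pi\Phi$ by (c). ∎

### 3.2 A Green form on the blow-up

Let $\pi:\tilde Y\to Y$ be the blow-up along $\Delta$, with exceptional divisor $\iota:E\hookrightarrow\tilde Y$. The manifold $\tilde Y$ is Kähler. The involution $\sigma$ acts by $-1$ on the normal bundle of $\Delta$, so it lifts to $\tilde Y$ and *fixes $E$ pointwise*.

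The cohomology of $\tilde Y$ is spanned by $\pi^*H^*(Y)$ and $\iota_*H^*(E)$ (see [V, Theorem 7.31]), and $\sigma$ acts trivially on the second space. Therefore
$$v-\sigma^*v\in\pi^*H^*(Y)\qquad\text{for every }v\in H^*(\tilde Y).\tag{3.2}$$

Let $s$ be the canonical section of $\mathcal O(E)$. Choose a hermitian metric for which $|s|$ is $\sigma$-invariant, and write $dd^c\log|s|=[E]-\theta$.

On $E$, let $Q$ be the quotient of the pull back of the normal bundle of $\Delta$ by $\mathcal O(E)|_E$. It has rank $k-1$. Both bundles in this quotient extend to $\tilde Y$, since the normal bundle is $pr_1^*T_X|_\Delta$. So there is a smooth closed real $(k-1,k-1)$-form $\eta$ on $\tilde Y$ whose restriction to $E$ represents $c_{k-1}(Q)$. By averaging we may take $\eta$ to be $\sigma$-invariant.

We recall the key formula for a blow-up (cf. [Fu, §6.7]):

($*$) *The pull back of the Thom class of $\Delta$ is the product of the Thom class of $E$ with $c_{k-1}(Q)$.*

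Indeed, near $E$ the pull back of the normal bundle splits smoothly as $\mathcal O(E)\oplus Q$, and its tautological section becomes $(s,0)$.

By ($*$), the forms $\theta\wedge\eta$ and $\pi^*\alpha$ are cohomologous. Choose a smooth $\sigma$-invariant form $\gamma$ with $dd^c\gamma=\theta\wedge\eta-\pi^*\alpha$, and put
$$g=\log|s|\;\eta+\gamma,\qquad\text{so that}\qquad dd^cg=[E]\wedge\eta-\pi^*\alpha.$$
Since $c_{k-1}(Q)$ has degree one on the fibers of $E\to\Delta$, we have $dd^c\pi_*g=[\Delta]-\alpha$. After subtracting the $\sigma$-invariant closed form $\pi^*\Pi\pi_*g$ from $\gamma$, we may also assume that
$$\int_{\tilde Y}g\wedge\pi^*(a\otimes b)=0\qquad\text{for all }a,b\in\mathcal H.\tag{3.3}$$

Now let $\xi=\pi^*(\omega_2-\omega_1)$. This is a closed form, and its pull back to $E$ is identically zero. Define
$$\Psi=g\wedge\xi+\pi^*B.$$
By (3.1), this integrable $(k,k)$-form satisfies $dd^c\Psi=0$ as a current, and $\sigma^*\Psi=-\Psi$.

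**Lemma 3.** *We have $\int_{\tilde Y}\Psi\wedge v=0$ for every smooth closed $(k,k)$-form $v$ on $\tilde Y$.*

*Proof.* Since $dd^c\Psi=0$, the integral depends only on the class of $v$. Since $\Psi$ is anti-invariant, it equals $\frac12\int\Psi\wedge(v-\sigma^*v)$. By (3.2) it is enough to treat $v=\pi^*(a\otimes b)$ with $a,b\in\mathcal H$.

We have $\int_YB\wedge(a\otimes b)=0$, because $\Pi U=0$. Next, (2.2) and (3.3) give
$$\int g\wedge\pi^*\big(a\otimes(\omega\wedge b)\big)=\int g\wedge dd^c\pi^*(a\otimes Ub)=\int_Xa\wedge Ub-\int_Y\alpha\wedge(a\otimes Ub).$$
Both terms on the right vanish by (c). The same argument applies to $(\omega\wedge a)\otimes b$, and the lemma follows. ∎

### 3.3 Restriction to a subvariety

Since $\Psi$ is singular along $E$, it is not automatic that Lemma 3 extends to currents of integration.

**Lemma 4.** *If $V\subset\tilde Y$ is an irreducible subvariety of dimension $k$, not contained in $E$, then $\int_V\Psi=0$.*

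*Proof.* Put $\tau=|s|^2$. Let $\Psi_\varepsilon$ be the smooth form obtained from $\Psi$ by replacing $\log|s|$ with $\frac12\log(\tau+\varepsilon)$. Using $dd^c\Psi=0$ and $[E]\wedge\xi=0$, we compute
$$dd^c\Psi_\varepsilon=\left(\frac{\varepsilon\,\theta}{\tau+\varepsilon}+\frac{\varepsilon}{(\tau+\varepsilon)^2}\cdot\frac{i\,\partial\tau\wedge\bar\partial\tau}{2\pi\tau}\right)\wedge\eta\wedge\xi.$$

Near a point of $E$, write $E=\{z=0\}$ and $\tau=e^{-u}|z|^2$. Then
$$\frac{\partial\tau\wedge\bar\partial\tau}{\tau}=e^{-u}dz\wedge d\bar z+O(|z|).$$
Moreover $dz\wedge d\bar z\wedge\xi=O(|z|)$, because $\xi$ pulls back to zero on $E$. It follows that
$$|dd^c\Psi_\varepsilon|\le C\left(\frac{\varepsilon}{\tau+\varepsilon}+\frac{\varepsilon\,\tau^{1/2}}{(\tau+\varepsilon)^2}\right)\le C'\varepsilon^{1/4}|s|^{-3/2}.$$

Let $u_\varepsilon=G(dd^c\Psi_\varepsilon)$, where $G$ is now the operator (b) on $\tilde Y$. Then
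$$|u_\varepsilon(x)|\le C\varepsilon^{1/4}\int_{\tilde Y}\mathrm{dist}(x,y)^{2-4k}\,|s(y)|^{-3/2}\,dy.$$
The last integral is bounded independently of $x$. To see this in a chart, integrate first over the $4k-2$ real directions along which $z$ is constant. The result is at most $C\big(1+\big|\log|z(x)-z(y)|\big|\big)\,|z(y)|^{-3/2}$. Its integral over a disc in the $z$-plane is bounded uniformly in $z(x)$. Thus $u_\varepsilon\to0$ uniformly.

The form $\Psi_\varepsilon-u_\varepsilon$ is smooth and $dd^c$-closed. If $v$ is the harmonic representative of the class of $V$, then (a) and Stokes' theorem give
$$\int_V(\Psi_\varepsilon-u_\varepsilon)=\int_{\tilde Y}(\Psi_\varepsilon-u_\varepsilon)\wedge v.$$
The function $\log|s|$ is integrable both on $V$ and on $\tilde Y$. Letting $\varepsilon\to0$ and applying Lemma 3 completes the proof. ∎

### 3.4 Proof of Theorem 2.

Let $\tilde\Gamma$ be the strict transform of $\Gamma$, and let $D$ be the effective cycle cut out on $\tilde\Gamma$ by $s$. The Poincaré–Lelong formula on $\tilde\Gamma$ gives
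$$dd^c\big(g\wedge[\tilde\Gamma]\big)=\eta\wedge[D]-\pi^*\alpha\wedge[\tilde\Gamma].$$
We test this identity against the function $r=\rho\circ pr_1\circ\pi$. On $\Gamma$ we have $pr_2=h\circ pr_1$, so (2.1) says that $dd^cr$ and $\xi$ agree on $\tilde\Gamma$. Using Lemma 4 we obtain
$$\int_Dr\,\eta-\int_\Gamma(pr_1^*\rho)\,\alpha=\int_{\tilde\Gamma}g\wedge\xi=-\int_\Gamma B.$$
By Lemma 2, this means that $\mathrm{str}\,N(h,\rho)=\int_Dr\,\eta$.

Write $D=\sum_ZD_Z$, where $D_Z$ lies over the connected component $Z$ of $\mathrm{Fix}(h)=\Gamma\cap\Delta$. On $D_Z$ the function $r$ is the constant $\rho(Z)$.

The index of $Z$ is the value of the Thom class of $\Delta$ on the part of $\Gamma$ near $Z$. Since $\tilde\Gamma\to\Gamma$ has degree one, ($*$) shows that this value is $\int_{D_Z}\eta$. Hence $\int_Dr\,\eta=\sum_Z\mathrm{ind}(Z)\rho(Z)$, and Theorem 2 is proved.

## 4. The sum of the Lyapunov exponents.

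### 4.1 The Green measure

We say that $f$ has *simple action on cohomology* if $M$ has a simple real eigenvalue $\lambda>1$ and all its other eigenvalues have smaller modulus. The eigenline then lies in some $H^{p,p}$ with $1\le p\le k-1$. This agrees with the usual definition in terms of dynamical degrees, because the spectral radius on $H^{r,s}$ is at most the geometric mean of those on $H^{r,r}$ and $H^{s,s}$ [Di].

We assume this from now on, and fix $\delta<\lambda$ larger than the moduli of the other eigenvalues.

The map $f_*$ is the transpose of $M$ under Poincaré duality. Choose real harmonic forms $a$ and $b$, of types $(p,p)$ and $(k-p,k-p)$, with
$$Ma=\lambda a,\qquad\Pi f_*b=\lambda b,\qquad\int_Xa\wedge b=1.$$
The spectral projector of $M$ for $\lambda$ is $v\mapsto(\int v\wedge b)\,a$. Put
$$a_i=\lambda^{-i}f^{i*}a,\qquad b_j=\lambda^{-j}f^j_*b.$$

We use the following result of Dinh and Sibony [DS, §§3–4]. Up to a common sign, $a_i$ and $b_j$ converge to the Green currents $T^+$ and $T^-$. These currents have continuous super-potentials, and the Green measure is
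$$\mu=T^+\wedge T^-=\lim_{j\to\infty}\lim_{i\to\infty}a_i\wedge b_j.\tag{4.1}$$
It is a mixing invariant probability measure, and it is the unique measure of maximal entropy [DTD].

**Lemma 5.** *The currents $a_i$ and $b_j$ have bounded mass. For every smooth function $\varphi$,*
$$\int_X\varphi\,a_i\wedge b_j=\int_X\varphi\,d\mu+O\big((\delta/\lambda)^i+(\delta/\lambda)^j\big).$$

*Proof.* For any smooth real $(q,q)$-form $u$, the forms $C\kappa^q\pm u$ are strongly positive when $C$ is large. So the mass of $a_i$ is at most $C\lambda^{-i}\int f^{i*}\kappa^p\wedge\kappa^{k-p}$. This quantity is cohomological and bounded, and similarly for $b_j$.

Write $f^*a-\lambda a=dd^cw$, with $w$ of type $(p-1,p-1)$. Then
$$\left|\int\varphi\,(a_{i+1}-a_i)\wedge b_j\right|=\lambda^{-i-j-1}\left|\int f^{i*}w\wedge dd^c\varphi\wedge f^j_*b\right|\le C\lambda^{-i-j}\int f^{i*}\kappa^{p-1}\wedge\kappa\wedge f^j_*\kappa^{k-p}.$$
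The last integral is again cohomological. It is $O(\delta^i\lambda^j)$, since $\lambda$ is not an eigenvalue on $H^{p-1,p-1}$. So the increments in $i$ are $O((\delta/\lambda)^i)$, uniformly in $j$.

In the same way the increments in $j$ are $O((\delta/\lambda)^j)$, uniformly in $i$. The lemma now follows from (4.1). ∎

### 4.2 The sum of the exponents as a finite sum over periodic points.

Recall that $P(t)=(t-\lambda)\sum_{n=1}^mq_nt^{n-1}$ is the minimal polynomial of $M$. It has integer coefficients, so $q_n\in\mathbf Z[\lambda]$.

**Theorem 3.** *Let $f$ be an automorphism of a compact Kähler manifold, with simple action on cohomology. For every cocycle $(\omega,\rho)$,*
$$\int_X\rho\,d\mu=\frac1{\lambda P'(\lambda)}\sum_{n=1}^mq_n\frac{S_n}{n},\tag{4.2}$$
*and*
$$\frac{S_n}{n\lambda^n}=\int_X\rho\,d\mu+O\big((\delta/\lambda)^n\big).\tag{4.3}$$
*In particular, the sum of the Lyapunov exponents of $\mu$ is given by (1.1).*

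*Proof.* Put $\nu=\int Na\wedge b$. We first show that
$$\nu=\lambda\int_X\rho\,d\mu,\tag{4.4}$$
by evaluating $\int N_na\wedge b$ in two ways.

The class $La$ has type $(p+1,p+1)$ and satisfies $MLa=\lambda La$. Since $\lambda$ is simple, $La=0$. Likewise $Lb=0$. So the commutator in (2.4) makes no contribution, and
$$\int N_na\wedge b=n\lambda^{n-1}\nu.$$

On the other hand, (2.3) and (c) give
$$\int N_na\wedge b=\int\rho_n\,f^{n*}a\wedge b+\int G(f^{n*}a)\wedge\omega\wedge b-\int Ua\wedge f^n_*b.$$
Since $\omega\wedge b=dd^cUb$, the second term on the right is $\int f^{n*}a\wedge Ub$. By the mass bounds of Lemma 5, the second and third terms are $O(\lambda^n)$. After a change of variables, the first term is
$$\lambda^n\sum_{j=0}^{n-1}\int\rho\;a_{n-j}\wedge b_j=\lambda^n\left(n\int\rho\,d\mu+O(1)\right),$$
again by Lemma 5. Dividing by $n\lambda^n$ and letting $n\to\infty$ proves (4.4).

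Let $\Pi_\lambda$ be the spectral projector for $\lambda$. Its image has even degree, so $\mathrm{str}(N\Pi_\lambda)=\nu$. We have
$$\sum_{n=1}^mq_nM^{n-1}=P'(\lambda)\,\Pi_\lambda,\qquad M^{n-1}=\lambda^{n-1}\Pi_\lambda+O(\delta^n).$$
Multiply each identity by $N$ and take supertraces. Theorem 1 and (4.4) then give (4.2) and (4.3).

Finally, for the Jacobian cocycle, $\int\rho\,d\mu=\chi(f)$ by the theorem of Oseledets. ∎

**Corollary 2.** *If $|\det Df^n|=1$ at all fixed points of $f^n$ for $1\le n\le m$, then $J_n=0$ for every $n$, and $\chi(f)=0$.*

This is immediate from Corollary 1 and (1.1). If $X$ is the blow-up of the plane at $r$ points, then $m\le r+1$, since $M$ fixes the canonical class and is the identity on $H^0$ and $H^4$.

### 4.3 Arithmetic nature and dependence on parameters.

**Theorem 4.** *Suppose that $X$ is projective, that $X$ and $f$ are defined over $\overline{\mathbf Q}\subset\mathbf C$, and that $f$ has simple action on cohomology. Then $\chi(f)$ is a linear combination, with coefficients in $\mathbf Q(\lambda)$, of logarithms of positive algebraic numbers. It is either zero or transcendental.*

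*Proof.* Each connected component of $\mathrm{Fix}(f^n)$ contains a $\overline{\mathbf Q}$-point, and at that point $\det Df^n$ is a nonzero algebraic number. So $J_n$ is the logarithm of a positive algebraic number. The first assertion follows from (1.1).

The second is Baker's theorem [Ba, Chapter 2]: a nonzero linear combination of logarithms of algebraic numbers, with algebraic coefficients, is transcendental. ∎

**Theorem 5.** *Let $\mathcal X\to\Lambda$ be a proper holomorphic submersion onto a connected manifold, with connected Kähler fibers. Let $F$ be an automorphism of $\mathcal X$ over $\Lambda$, inducing $f_y$ on the fiber over $y$. Then each function $y\mapsto J_n(f_y)$ is pluriharmonic. If one $f_y$ has simple action on cohomology, then they all do, and $y\mapsto\chi(f_y)$ is pluriharmonic. In particular it is constant when $\Lambda$ is compact.*

*Proof.* The action on cohomology is locally constant in $y$. By (1.1) it is therefore enough to treat $J_n$.

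By Kodaira–Spencer [KS], locally on $\Lambda$ there is a smooth family of Kähler metrics on the fibers. The operators $\Pi$ and $G$ then depend smoothly on $y$, because the Hodge numbers are constant. By Theorem 2, $J_n(f_y)=\mathrm{str}\,N_n$ is a smooth function of $y$. So it suffices to prove that it is pluriharmonic on a dense open set.

Let $\mathcal Z\to\mathcal S\to\Lambda$ be the Stein factorization of the reduced fixed locus $\mathcal Z$ of $F^n$. The points of $\mathcal S$ over $y$ are the connected components of $\mathrm{Fix}(f_y^n)$. The fiberwise Jacobian of $F^n$ is a nowhere vanishing holomorphic function on $\mathcal Z$, so it descends to $\mathcal S$.

Outside a nowhere dense analytic subset of $\Lambda$, the finite map $\mathcal S\to\Lambda$ is an unramified covering, possibly empty. Along each local sheet the index is constant, by homotopy invariance. Thus $J_n$ is locally an integer combination of functions $\log|u|$, with $u$ holomorphic and nowhere zero. This proves the theorem. ∎

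*Remark.* Let $W$ be a hermitian holomorphic vector bundle to which $f$ lifts. The logarithm of the norm of the lift on $\det W$ is a cocycle. So (4.2) also computes the sum of the Lyapunov exponents of $W$ with respect to $\mu$. The method says nothing about the individual exponents.

*Remark.* Holomorphy is essential. For a hyperbolic automorphism of a real torus, a small smooth perturbation near one orbit of large period $n$ can change $J_n$ while leaving $J_1,\dots,J_{n-1}$ and the action on cohomology unchanged. So Corollary 1 fails for diffeomorphisms.
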